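\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{construction}[theorem]{Construction}
\newenvironment{proof}{\noindent{\bf Proof:}}{\quad\hfill$\Box$\vspace*{2ex}}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\CC}{{\rm CC}}
\newcommand{\DC}{{\rm DC}}
\newcommand{\TP}{{\rm TP}}

\begin{document}

\title{Nearly Optimal Circulant Graphs and Additive Bases\\ of Fixed Order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For fixed $h$, a circulant graph of degree $d$ and diameter $h$ has at most $(1+o(1))d^h/h!$ vertices. The same bound holds for circulant digraphs and for the range of an additive $h$-basis with $d$ elements. The known constructions miss it by a factor exponential in $h$. We reduce this factor to $O(h\log h)$ in all three problems, which determines the exponential growth rate of their leading constants. We also prove that, for circulant graphs and digraphs of any fixed diameter $h$, the largest order divided by $d^h$ converges as $d\to\infty$. Both results rest on a substitute for transversal designs in cyclic groups.

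\medskip
\noindent {\it Key words and phrases\/}: Circulant graphs, degree--diameter problem, additive bases, postage stamp problem, transversal designs

\smallskip
\noindent {\it AMS subject classifications\/}: Primary 05C35, 11B13; Secondary 05B40.
\end{abstract}

\section{Introduction}

Circulant graphs are the Cayley graphs of cyclic groups. They serve as models of loop networks and memory organizations \cite{WC}, and they form one of the main classes in the degree--diameter problem \cite{MS}. Their diameter is an additive quantity: it is the number of generators needed to write every residue as a sum. The corresponding question for an interval of integers is the postage stamp problem, which goes back to Rohrbach \cite{Roh}. Graham and Sloane \cite{GS} studied the interval and modular versions together.

Write $\CC(d,h)$ and $\DC(d,h)$ for the largest orders of a circulant graph and of a circulant digraph with degree at most $d$ and diameter at most $h$. Write $n(d,h)$ for the largest range of an $h$-basis with at most $d$ elements. We keep $h$ fixed and let $d$ grow. Each of the three functions then lies between $(1-o(1))(d/h)^h$, which comes from digit expansions, and $(1+o(1))d^h/h!$, which comes from counting sums. Thus, if an asymptotic bound is written as $(\gamma d/h)^h$, the relevant values of $\gamma$ lie between $1$ and $e$.

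Many improvements of the digit construction are known. For intervals, see Mrose \cite{Mrose} and Kohonen \cite{Koh}. For cyclic groups, see Macbeth, \v{S}iagiov\'a and \v{S}ir\'a\v{n} \cite{MSS}, Vetr\'{\i}k \cite{Vet}, and Jia and Shen \cite{JS}. The closest work to ours is that of Bevan, Erskine and Lewis \cite{BEL}. They found good families of small diameter and combined them to reach every diameter, obtaining for large $h$ values of $\gamma$ near $1.20$ for graphs and $1.27$ for digraphs. As far as we know, no earlier construction reaches $\gamma=1.3$ in any of the three problems. By contrast, Cames van Batenburg and Korsky \cite{CK} recently showed that unrestricted graphs asymptotically attain their counting bound, the Moore bound, for every fixed diameter.

We prove that $\gamma$ can be taken to tend to $e$ in all three problems. More precisely, the counting bound is attained up to the factor $3.1\,h\ln(28h)$. Table~\ref{tab} shows some of the resulting values. We also show that $\CC(d,h)/d^h$ and $\DC(d,h)/d^h$ converge.

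The method is to inflate a small covering structure with a transversal design. This is the weighting principle of design theory \cite{Wilson}, which Blokhuis and Lam \cite{BL} and Davydov et al.\ \cite{DGMP} have applied to covering codes. In a vector space one replaces each generator by a line, and chooses the lines in general position. A cyclic group has only one subgroup of each order, so it has no such lines. Our main step is to show that arithmetic progressions can replace them with negligible loss. We also reserve one summand for an unstructured covering, in the spirit of the covering codes of Krivelevich, Sudakov and Vu \cite{KSV}, where a factor of order $h\log h$ arises as well.

Section~2 gives the definitions and the two constructions that we need. Section~3 proves the lower bounds, and Section~4 proves convergence. The main theorems are collected in Section~5.

\begin{table}
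\caption{Bounds on $\gamma$ for $\CC(d,h)$, $\DC(d,h)$ and $n(d,h)$}\label{tab}
\centering
\begin{tabular}{c|ccccc}
\hline
$h$ & $10$ & $20$ & $50$ & $100$ & $1000$\\
\hline
lower bound of this paper & $1.31$ & $1.78$ & $2.22$ & $2.43$ & $2.67$\\
\hline
upper bound $h/(h!)^{1/h}$ & $2.21$ & $2.41$ & $2.57$ & $2.64$ & $2.71$\\
\hline
\end{tabular}
\end{table}

\section{Preliminaries}

\subsection{Definitions and Notations}

For integers $i\le j$, let $[i,j]=\{i,i+1,\ldots,j\}$. For subsets $A,B$ of an abelian group, $A+B$ is their sumset, and $rA$ is the set of sums of exactly $r$ elements of $A$, repetitions allowed. The dilate $\{ma:a\in A\}$ is written $m\cdot A$. A set $A$ is {\it symmetric} if $A=-A$.

The {\it circulant digraph} with {\it connection set} $S\subseteq\bbZ_n\setminus\{0\}$ has vertex set $\bbZ_n$ and arcs from $x$ to $x+s$ for $s\in S$. Its degree is $|S|$. Its diameter is at most $h$ if and only if $h(S\cup\{0\})=\bbZ_n$. If $S$ is symmetric, we regard it as an undirected {\it circulant graph}.

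A set $A$ of positive integers is an {\it $h$-basis for $[0,n]$} if $[0,n]\subseteq h(A\cup\{0\})$. The largest such $n$ is its {\it range}. Reducing a basis modulo $n(d,h)+1$ shows that
\begin{equation}\label{red}
\DC(d,h)\ge n(d,h)+1.
\end{equation}
Throughout, $h\ge2$.

\subsection{Upper Bounds}

A set with at most $d$ elements has at most $\binom{d+h}{h}$ multisubsets of size at most $h$. This gives the standard counting bound.

\begin{lemma}\label{upper}
Each of $\CC(d,h)$, $\DC(d,h)$ and $n(d,h)$ is at most
$$\binom{d+h}{h}=\frac{d^h}{h!}+O_h(d^{h-1}).$$
\end{lemma}

\subsection{Two Covering Lemmas}

The first lemma is a well-known form of a result of Lorentz \cite{Lor}.

\begin{lemma}\label{compl}
For every nonempty $T\subseteq\bbZ_M$, there is a set $C_0\subseteq\bbZ_M$ with $C_0+T=\bbZ_M$ and $|C_0|\le M(1+\ln|T|)/|T|$.
\end{lemma}

\begin{proof}
Select each residue independently with probability $p=(\ln|T|)/|T|$. A given residue is left uncovered with probability $(1-p)^{|T|}\le 1/|T|$. Add one element for each uncovered residue. The expected size of the resulting set is at most $Mp+M/|T|$.
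\end{proof}

The second lemma is the digit construction. We use it only for small leftover sets.

\begin{lemma}\label{digit}
Let $Z$ be a nonempty finite set of nonnegative integers, and let $M,N\ge1$. There is a set $A$ of nonnegative integers such that
$$Z+M\cdot[0,N-1]\subseteq hA\qquad\text{and}\qquad |A|\le h\left\lceil(|Z|N)^{1/h}\right\rceil+|Z|.$$
\end{lemma}

\begin{proof}
Put $b=\lceil(|Z|N)^{1/h}\rceil$ and $b_0=\lceil N/b^{h-1}\rceil$. Let
$$A=\bigl(Z+M\cdot[0,b_0-1]\bigr)\cup\bigcup_{i=0}^{h-2}(Mb_0b^i)\cdot[0,b-1].$$
Every $u\in[0,N-1]$ has a mixed-radix expansion with radices $b_0,b,\ldots,b$, and this proves the inclusion. Also $|Z|b_0\le b+|Z|$, so $|A|\le hb+|Z|$.
\end{proof}

\subsection{Transversal Progressions}

Let $K\ge r\ge1$. A {\it system of transversal progressions} $\TP(r,K;N,J)$ is a list of integers $g_0,\ldots,g_{K-1}$ with the following property. For any $r$ distinct indices $a_1,\ldots,a_r$, every integer is congruent modulo $N$ to a sum
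$$j_1g_{a_1}+\cdots+j_rg_{a_r}\qquad\text{with } j_1,\ldots,j_r\in[-J,J].$$
Necessarily $N\le(2J+1)^r$. The model is a set of $K$ lines through the origin of $\mathbb F_q^r$, any $r$ of which span the space. Such lines are equivalent to a linear transversal design of strength $r$, and Vandermonde vectors provide them when $q\ge K$.

The next theorem achieves $N\sim(2J+1)^r$ in a cyclic group. We perturb the lattice $L\cdot\bbZ^r$ so that its quotient becomes cyclic, an idea also used by Paz and Schnorr \cite{PS}. The perturbation is chosen to be divisible by all the Vandermonde determinants, so that one lattice serves every choice of $r$ indices.

\begin{theorem}\label{TP}
Let $K\ge r\ge1$ and $D=\prod_{0\le a<b<K}(b-a)$. There is an integer $c=c(r,K)\ge0$ such that, for every positive integer $L$ coprime to $D$, the integers
$$g_a=\sum_{i=0}^{r-1}a^iL^iD^{r-1-i},\qquad a\in[0,K-1],$$
form a $\TP\bigl(r,K;L^r,\lfloor(L+c)/2\rfloor\bigr)$. Here $0^0=1$.
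\end{theorem}

\begin{proof}
Let $e_0,\ldots,e_{r-1}$ be the standard basis of $\bbZ^r$. Define a homomorphism $\varphi:\bbZ^r\to\bbZ_{L^r}$ by $\varphi(e_i)=L^iD^{r-1-i}$. Let $\Theta$ be the matrix with $\Theta e_i=e_{i+1}$ for $i<r-1$ and $\Theta e_{r-1}=0$. Checking on the basis vectors gives
\begin{equation}\label{shift}
L\varphi(z)=D\varphi(\Theta z)\qquad\text{for all }z\in\bbZ^r.
\end{equation}

Fix distinct indices $a_1,\ldots,a_r$, and let $V$ be the matrix whose $\ell$th column is $(1,a_\ell,\ldots,a_\ell^{r-1})^{T}$. Then, for $j\in\bbZ^r$,
$$\varphi(Vj)=j_1g_{a_1}+\cdots+j_rg_{a_r}\pmod{L^r}.$$
The Vandermonde determinant $\det V$ divides $D$. Hence
$$E=DV^{-1}\Theta V$$
is an integer matrix. It is nilpotent and does not depend on $L$. Let $c$ be the largest sum of absolute values in a row of $E$, taken over all choices of the indices. Since $VE=D\Theta V$, equation (\ref{shift}) gives
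\begin{equation}\label{kernel}
\varphi\bigl(V(LI-E)y\bigr)=L\varphi(Vy)-D\varphi(\Theta Vy)=0\qquad\text{for all }y\in\bbZ^r.
\end{equation}

Now let $x\in\bbZ_{L^r}$. We have $g_{a_1}\equiv D^{r-1}\pmod L$, so $g_{a_1}$ is a unit modulo $L^r$. Thus $x=\varphi(Vj')$ for some $j'\in\bbZ^r$. The matrix $LI-E$ is invertible over the rationals because $E$ is nilpotent. Put $\xi=(LI-E)^{-1}j'$, and choose $y\in\bbZ^r$ with $\|\xi-y\|_\infty\le1/2$. The integer vector
$$j=j'-(LI-E)y=(LI-E)(\xi-y)$$
satisfies $\|j\|_\infty\le(L+c)/2$. By (\ref{kernel}), $\varphi(Vj)=x$.
\end{proof}

\begin{construction}[Weighting by Progressions]\label{weight}
Let $g_0,\ldots,g_{K-1}$ be a $\TP(r,K;N,J)$, and let $M\ge1$. Let $P$ be a finite set of integers, each $t\in P$ having an index $a(t)\in[0,K-1]$. Put
$$S=\{t+Mjg_{a(t)}:\ t\in P,\ j\in[-J,J]\}.$$
Then the following hold.
\begin{enumerate}[(i)]
\item $|S|\le(2J+1)|P|$.
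\item If $P$ is symmetric and $a(-t)=a(t)$ for all $t\in P$, then $S$ is symmetric.
\item If $x$ is congruent modulo $M$ to a sum of $r$ elements of $P$ with distinct indices, then $x$ is congruent modulo $MN$ to an element of $rS$.
\end{enumerate}
\end{construction}

\begin{proof}
Parts (i) and (ii) are immediate. For (iii), write $x=t_1+\cdots+t_r+My$, where the indices $a(t_i)$ are distinct. Choose $j_i\in[-J,J]$ with $y\equiv\sum_i j_ig_{a(t_i)}\pmod N$. Then $x\equiv\sum_i(t_i+Mj_ig_{a(t_i)})\pmod{MN}$.
\end{proof}

\section{Determining the Growth Rate of the Leading Constants}

In this section $r=h-1$, and $K\ge r$ is a fixed integer. Implied constants depend only on $h$ and $K$. Define
$$\lambda=1+\ln\left(2^r\binom Kr\right),\qquad
\vartheta=\vartheta(h,K)=\lambda\left(1+\frac1r\right)^{r}\prod_{i=0}^{r-1}\left(1-\frac iK\right)^{-1}.$$

\subsection{A Sumset with a Thin Complement}

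We first build a set $S$ such that $rS$ covers the integers efficiently by translation.

\begin{proposition}\label{main}
Let $M=3^K$. For every sufficiently large $d$, there are sets $S,C\subseteq\bbZ$, a positive integer $R=O(d^r)$, and a real number
$$Y=\frac{d^r}{r!\,\vartheta}\bigl(1+O(1/d)\bigr)$$
with the following properties.
\begin{enumerate}[(i)]
\item $S$ is symmetric, $S\subseteq[-R,R]$, and $|S|\le rd/h$.
\item $C+rS=\bbZ$.
\item $|C\cap[u,u+X]|\le X/Y+M$ for all integers $u$ and $X\ge0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $P=\{\pm3^a:a\in[0,K-1]\}$, and give $\pm3^a$ the index $a$. Let $T$ be the set of sums of $r$ elements of $P$ with distinct indices. Balanced ternary expansions are unique, and all these sums have absolute value less than $M/2$. So $T$ consists of exactly $2^r\binom Kr$ integers, which are distinct modulo $M$. By Lemma~\ref{compl}, there is a set $C_0\subseteq[0,M-1]$ with $|C_0|\le M\lambda/|T|$ such that $C_0+T$ meets every residue class modulo $M$.

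Take $D$ and $c$ from Theorem~\ref{TP}. Let $L$ be the largest integer with $L\equiv1\pmod D$ and $2K(L+c+1)\le rd/h$. Then
$$L=\frac{rd}{2hK}+O(1).$$
Put $N=L^r$ and $J=\lfloor(L+c)/2\rfloor$. Apply Construction~\ref{weight} to $P$ with the $\TP(r,K;N,J)$ of Theorem~\ref{TP}. The resulting set $S$ is symmetric, and $|S|\le2K(L+c+1)\le rd/h$. Since $g_a=O(L^{r-1})$ and $J=O(L)$, its elements are $O(d^r)$. This proves (i).

Let $C=C_0+(MN)\cdot\bbZ$. Given an integer $x$, choose $c_0\in C_0$ such that $x-c_0$ is congruent modulo $M$ to an element of $T$. By Construction~\ref{weight}(iii), $x-c_0\in rS+(MN)\cdot\bbZ$. This proves (ii).

Finally, put $Y=|T|N/\lambda$. Then
$$|C\cap[u,u+X]|\le|C_0|\left(\frac{X}{MN}+1\right)\le\frac XY+M,$$
which is (iii). Moreover,
$$Y=\frac{2^r}{\lambda}\binom Kr\left(\frac{rd}{2hK}\right)^r\bigl(1+O(1/d)\bigr)=\frac{d^r}{r!\,\vartheta}\bigl(1+O(1/d)\bigr).$$
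\end{proof}

\subsection{The Case of Circulant Graphs}

\begin{lemma}\label{graphs}
There is a number $n_d=d^h/(h!\,\vartheta)-O(d^{h-1})$ such that, for every positive integer $n\le n_d$, some circulant graph of order $n$ has degree at most $d$ and diameter at most $h$.
\end{lemma}

\begin{proof}
We may assume that $d$ is large. Take $S,C,R,Y$ from Proposition~\ref{main}, and put
$$X=\left\lfloor Y\left(\frac{d}{2h}-M\right)\right\rfloor-2rR,\qquad C'=C\cap[-rR,X+rR].$$
By property (iii), $|C'|\le d/(2h)$. Hence the symmetric set $A=S\cup C'\cup(-C')$ has at most $rd/h+d/h=d$ elements.

Let $x\in[0,X]$. By property (ii), $x=y+s$ with $y\in C$ and $s\in rS$. Since $|s|\le rR$, we have $y\in C'$. Thus $[0,X]\subseteq hA$, and by symmetry $[-X,X]\subseteq hA$.

For $n\le2X+1$, reduce $A$ modulo $n$ and discard zero. This gives the required connection set. Finally, $2X+1=dY/h-O(d^r)$, and $h\cdot r!=h!$.
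\end{proof}

The degree can be made exactly $d$ when $n>d$ and $n\not\equiv d\pmod2$. To do so, add $n/2$ to the connection set if $d$ is odd and $n/2$ is absent, and then add pairs $\pm s$.

\subsection{The Case of Additive Bases and Circulant Digraphs}

\begin{lemma}\label{bases}
We have
$$\DC(d,h)>n(d,h)\ge\frac{d^h}{h!\,\vartheta}-O\bigl(d^{\,h-1/h}\bigr).$$
\end{lemma}

\begin{proof}
The first inequality is (\ref{red}). For the second, take $S,C,R,Y$ from Proposition~\ref{main}. Put $S^*=S+R$ and $C^*=C-rR$. Then $S^*\subseteq[0,2R]$ and $C^*+rS^*=\bbZ$.

Lemma~\ref{digit}, with $Z=\{0\}$, gives a set $A_0$ of $O(d^{r/h})$ nonnegative integers such that $[0,2rR-1]\subseteq hA_0$. Put
$$X=\left\lfloor Y\left(\frac dh-M-|A_0|\right)\right\rfloor,\qquad A=A_0\cup S^*\cup(C^*\cap[0,X]).$$
By properties (i) and (iii), $|A|\le d$.

Let $x\in[2rR,X]$, and write $x=y+s$ with $y\in C^*$ and $s\in rS^*$. Since $0\le s\le2rR$, we have $y\in[0,X]$, so $x\in hA$. Smaller nonnegative integers lie in $hA_0$. Therefore $A\setminus\{0\}$ is an $h$-basis for $[0,X]$, and $X=dY/h-O(d^{r+r/h})$ has the stated size.
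\end{proof}

\subsection{The Choice of $K$}

\begin{lemma}\label{const}
Let $\vartheta_h=\min_{K\ge h-1}\vartheta(h,K)$. Then $\vartheta_h\le3.1\,h\ln(28h)$ for all $h\ge2$, and $\vartheta_h\le(e+o(1))h\ln h$ as $h\to\infty$.
\end{lemma}

\begin{proof}
The minimum exists because $\lambda\to\infty$ with $K$. We use the estimates
$$\left(1+\frac1r\right)^r<e,\qquad \prod_{i=0}^{r-1}\left(1-\frac iK\right)\ge1-\frac{r^2}{2K},\qquad \lambda\le1+r\ln\frac{2eK}{r}.$$
For $K=5r^2$ they give
$$\vartheta(h,K)\le\frac{10e}{9}\bigl(1+r\ln(10er)\bigr)\le3.1\,h\ln(28h).$$
For $K=\lceil r^2\ln h\rceil$, the product is $1-o(1)$ and $\lambda\le(1+o(1))h\ln h$.
\end{proof}

The lower bounds in Table~\ref{tab} are the numbers $h\bigl(3.1\,h\ln(28h)\,h!\bigr)^{-1/h}$, rounded down.

\section{Convergence for Circulant Graphs and Digraphs}

In this section we weight an arbitrary circulant, using transversal progressions with $r=h$. One good circulant then yields almost equally good ones of all large degrees. Let $F$ denote either $\CC$ or $\DC$.

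\begin{lemma}\label{lift}
For every $m\ge h$,
$$\liminf_{d\to\infty}\frac{F(d,h)}{d^h}\ge\frac{F(m,h)}{\mu^h},\qquad\text{where }\mu=m+1+4h(m+2)^{1-1/h}.$$
\end{lemma}

\begin{proof}
Let $M=F(m,h)$, and take a connection set in $\bbZ_M$ of size at most $m$ that gives diameter at most $h$. Let $P$ be the set of integers in $[-M/2,M/2]$ whose residues belong to it. Then $|P|\le m+1$, and $P$ is symmetric in the undirected case. Put $K=m+1$. In the directed case, give the elements of $P$ distinct indices in $[0,K-1]$. In the undirected case, let two elements share an index exactly when they are opposite.

Let $Z\subseteq[0,M-1]$ consist of the residues that are
\begin{enumerate}[(a)]
\item sums of at most $h-1$ elements of $P$, or
\item sums of $h$ elements of $P$, two of which are equal.
\end{enumerate}
Then $0\in Z$ and $|Z|\le2(m+2)^{h-1}$. Every residue outside $Z$ is a sum of exactly $h$ distinct elements of $P$. No two of these are opposite, since otherwise (a) would apply. So their indices are distinct.

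Take $D$ and $c$ from Theorem~\ref{TP} for the parameters $h$ and $K$. Let $L\equiv1\pmod D$ be positive, and put $N=L^h$. Construction~\ref{weight} gives a set $S$ of size at most $(m+1)(L+c+1)$, symmetric in the undirected case. Modulo $MN$, the set $hS$ contains every class whose reduction modulo $M$ lies outside $Z$.

The remaining classes are represented by $Z+M\cdot[0,N-1]$. By Lemma~\ref{digit}, this set lies in $hA$ for some $A$ with
$$|A|\le h|Z|^{1/h}L+h+|Z|\le2h(m+2)^{1-1/h}L+O_{m,h}(1).$$
Reduce $S\cup A\cup(-A)$ modulo $MN$ and discard zero. We obtain a circulant of the required kind with order $ML^h$, diameter at most $h$, and degree at most $\mu L+O_{m,h}(1)$.

For large $d$, we can choose $L=d/\mu-O_{m,h}(1)$ in the class $1$ modulo $D$ so that this degree is at most $d$. The lemma follows.
\end{proof}

\begin{corollary}\label{limit}
The sequence $F(d,h)/d^h$ converges as $d\to\infty$.
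\end{corollary}

\begin{proof}
The sequence is bounded by Lemma~\ref{upper}. In Lemma~\ref{lift}, let $m\to\infty$ along a subsequence on which $F(m,h)/m^h$ tends to its upper limit. Since $\mu/m\to1$, the lower limit is at least the upper limit.
\end{proof}

\section{Conclusion}

Lemmas~\ref{upper}, \ref{graphs}, \ref{bases} and \ref{const}, together with Corollary~\ref{limit}, give the following two theorems. In both, the constant $\vartheta_h$ satisfies
$$\vartheta_h\le3.1\,h\ln(28h)\quad(h\ge2),\qquad \vartheta_h\le(e+o(1))h\ln h\quad(h\to\infty).$$

\begin{theorem}
For every $h\ge2$, the limits
$$\lim_{d\to\infty}\frac{\CC(d,h)}{d^h}\qquad\text{and}\qquad\lim_{d\to\infty}\frac{\DC(d,h)}{d^h}$$
exist, and both lie between $1/(h!\,\vartheta_h)$ and $1/h!$. Furthermore, for every order $n$ there is a circulant graph of diameter at most $h$ whose degree is at most $(1+o(1))(h!\,\vartheta_h n)^{1/h}$ as $n\to\infty$.
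\end{theorem}

\begin{theorem}
For every $h\ge2$,
$$\frac{1}{h!\,\vartheta_h}\le\liminf_{d\to\infty}\frac{n(d,h)}{d^h}\le\limsup_{d\to\infty}\frac{n(d,h)}{d^h}\le\frac1{h!}.$$
\end{theorem}

Since $\vartheta_h^{1/h}=1+O((\log h)/h)$, Stirling's formula now determines the growth rate.

\begin{corollary}
Let $F$ be any of $\CC$, $\DC$ and $n$. Then
$$\lim_{h\to\infty}\ h\left(\liminf_{d\to\infty}\frac{F(d,h)}{d^h}\right)^{1/h}=e.$$
\end{corollary}

We have not determined the leading constant for any fixed $h$, and for very small $h$ the earlier constructions remain better. It is also open here whether $n(d,h)/d^h$ converges. In Section~3, the factor $h\log h$ enters only through Lemma~\ref{compl}, applied to the set $T$ of Proposition~\ref{main}. A more efficient covering by translates of that one set would improve all three lower bounds.

\end{document}
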